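\documentclass{elsarticle}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ent}{\mathrm{h}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\begin{frontmatter}
\title{Clique versus Stable Set for Graphs with a Forbidden Induced Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every graph $H$, the clique versus stable set problem on an $n$-vertex graph with no induced copy of $H$ has deterministic communication complexity $(\log n)^{1+o(1)}$. In particular, $2^{(\log n)^{1+o(1)}}$ cuts suffice to separate every clique of such a graph from every stable set disjoint from it. For unrestricted graphs, the right exponent of $\log n$ in both statements is $2$.
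\end{abstract}

\end{frontmatter}

Throughout, $G$ is a graph with vertex set $V$ and complement $\overline G$. We write $n=|V|$ and $D=\log n$, with logarithms in base $2$. A graph is \emph{$H$-free} if it has no induced copy of $H$, and a class of graphs is \emph{hereditary} if it is closed under taking induced subgraphs. In the \emph{clique versus stable set problem} of Yannakakis~\cite{Yan}, two players know $G$, Alice holds a clique $K$, Bob holds a stable set $S$, and they must decide whether $K$ meets $S$. Let $\cc(G)$ be the least number of bits that a deterministic protocol for this problem exchanges in the worst case. A \emph{CS-separator} is a family of cuts $(X,V\setminus X)$ such that, whenever $K$ and $S$ are disjoint, one of the cuts has $K\subseteq X$ and $S\subseteq V\setminus X$.

Singletons show that $\cc(G)\ge\log n$. Yannakakis proved that $\cc(G)=O(\log^2 n)$, which gives CS-separators of size $n^{O(\log n)}$. G\"o\"os~\cite{Goos} found graphs with no polynomial CS-separator, and after the work of G\"o\"os, Pitassi and Watson~\cite{GPW}, Balodis et al.~\cite{Bal} and Pabbaraju~\cite{Pab}, both upper bounds are known to be tight. Bousquet, Lagoutte and Thomass\'e~\cite{BLTcs} conjectured that forbidding any one induced subgraph changes the picture: for every $H$, the $H$-free graphs should have polynomial CS-separators. They proved this when $H$ is a split graph or the path $P_5$. They also proved it for graphs excluding both $P_k$ and $\overline{P_k}$, using the linear-size complete or anticomplete pairs that give these graphs the Erd\H{o}s--Hajnal property~\cite{BLTpaths}. That property is now known without excluding $\overline{P_k}$~\cite{Ngu,HZZ}. Linear-size pairs, however, require a finite list of excluded graphs to contain both a forest and the complement of a forest~\cite{CSSS}, so they are not available for a single $H$ with five or more vertices. Further classes were treated in~\cite{BLMP,CS,LT}. To our knowledge, no bound of the form $n^{o(\log n)}$ was known for a general $H$.

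We show that for every $H$, all $H$-free graphs satisfy $\cc(G)\le(\log n)^{1+o(1)}$ (Theorem~\ref{main}). Thus the exponent of $\log n$ is $2$ for the class of all graphs and $1$ for every other infinite hereditary class. This proves the conjecture of~\cite{BLTcs} up to the term $o(1)$, and in the stronger setting of deterministic protocols. The polynomial bound itself remains open, and since the proof uses compactness it gives no explicit rate for the $o(1)$.

The only earlier result on $H$-free graphs that we need is due to R\"odl. Fox and Sudakov gave a proof with better bounds.

\begin{theorem}[\cite{Rodl,FS}]\label{rodl}
For every graph $H$ and every $\xi>0$ there is $\delta>0$ such that every $H$-free graph $G$ has a set $X$ of at least $\delta n$ vertices that spans at most $\xi\binom{|X|}{2}$ edges in one of $G$ and $\overline G$.
\end{theorem}

Protocols yield separators and linear programs, as Yannakakis observed.

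\begin{theorem}[\cite{Yan}]\label{yan}
Every graph $G$ has a CS-separator of size at most $2^{\cc(G)}$. If $G$ is perfect, then its stable set polytope is a projection of a polytope with at most $2^{\cc(G)}+n$ facets.
\end{theorem}

\begin{proof} (sketch)
The pairs $(K,S)$ that produce a given transcript form a product set. For each transcript with answer ``disjoint'', take for $X$ the union of its cliques. These cuts form a CS-separator. The same product sets express the matrix $(1-|K\cap S|)$ as a sum of at most $2^{\cc(G)}$ nonnegative matrices of rank one. The stable set polytope of a perfect graph is defined by the clique and nonnegativity inequalities, so the factorization theorem of~\cite{Yan} applies.
\end{proof}

Our proof has two halves. Lemmas~\ref{closure} to~\ref{key} show that a random clique of a sparse $H$-free graph has a partial description that is nearly as informative about each vertex of the clique as it is long. Otherwise we could resample pieces of the clique independently of each other, and so destroy its edges one after another until $H$ appears. Lemmas~\ref{codebook} to~\ref{learn} turn such descriptions, which work only on average and may have any length, into a deterministic protocol.

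\bigskip

The first lemma organizes the destruction of edges. To \emph{substitute} a graph $C$ for a vertex $v$ of a graph $F$ is to replace $v$ by a copy of $C$, all of whose vertices are joined to the former neighbors of $v$. Doing this at every vertex gives the graph $F[C]$. The \emph{powers} of $C$ are $C^1=C$ and $C^{q}=C[C^{q-1}]$. Every coloring of the vertices of $C^q$ with $q$ colors has a monochromatic induced copy of $C$. This well-known fact follows by induction, since either the last color occurs in each copy of $C^{q-1}$, or some copy avoids it.

Let $X_1,\dots,X_k$ be disjoint nonempty sets of vertices of a graph $F_0$. A \emph{transversal} consists of one vertex from each $X_j$. A \emph{rewiring} of $F_0$ is a graph on the same vertex set that differs from $F_0$ only on pairs whose ends lie in two different sets $X_j$.

\begin{lemma}\label{closure}
Let $\cR$ be a hereditary class containing all complete graphs. Suppose that for every graph $F\notin\cR$ there is an integer $k$ such that every $F_0\in\cR$, with any choice of $X_1,\dots,X_k$, has an $F$-free rewiring in which no transversal is a clique. Then $\cR$ contains all graphs.
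\end{lemma}

\begin{proof}
Let $J$ be a graph whose powers all belong to $\cR$, and let $J'$ be obtained from $J$ by deleting an edge $xy$. We show that all powers of $J'$ belong to $\cR$. The lemma follows by starting from a complete graph $J$ and deleting edges one at a time.

Let $\cC$ be the class of induced subgraphs of powers of $J$. It is closed under substitution. Call a graph $F$ \emph{good} if $F[C]\in\cR$ for every $C\in\cC$. Good graphs belong to $\cR$, and the one-vertex graph is good. It is therefore enough to prove that if $F$ is good, then so is the graph $F'$ obtained by substituting $J'$ for one vertex $v$ of $F$.

Suppose that $F'[C]\notin\cR$ for some $C\in\cC$, and let $k$ be the integer associated with $F'[C]$. Let $J_1$ be a single vertex, called \emph{special}. Obtain $J_{l}$ from $J$ by substituting $J_{l-1}$ for $y$ and declaring $x$ special as well. Then $J_k\in\cC$. Its special vertices can be numbered $a_1,\dots,a_k$ so that, for all $i<j$, there is an induced copy of $J$ in $J_k$ with $x=a_i$, $y=a_j$ and no other special vertex.

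Put $q=2^{\binom k2}$. Define $C_i=C^{q_i}$ for $i=1,\dots,k$, where $q_1=q$ and $q_i=q^{|V(C_1)|\cdots|V(C_{i-1})|}$. Build $F_0$ from $F$ by substituting $J_k$ for $v$, then $C_i$ for each $a_i$ and $C$ for every other vertex. Since $F$ is good and $\cR$ is hereditary, $F_0\in\cR$. Let $X_i=V(C_i)$, and let $F_1$ be an $F'[C]$-free rewiring in which no transversal is a clique.

Color each transversal by the graph on $\{1,\dots,k\}$ that it induces in $F_1$. Each vertex of $X_k$ defines a coloring of $X_1\times\dots\times X_{k-1}$, and there are at most $q_k$ such colorings. Hence we can shrink $X_k$ to a copy of $C$ so that the color of a transversal does not depend on its last vertex. Treat $X_{k-1},\dots,X_1$ in the same way. All remaining transversals now induce the same graph, which has a non-edge $ij$. So $F_1$ has no edge between the copies of $C$ left in $X_i$ and $X_j$. The copy of $J$ through $a_i$ and $a_j$ has thus become a copy of $J'[C]$, and together with the rest of $F$ it gives an induced $F'[C]$ in $F_1$. This is a contradiction.
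\end{proof}

All random variables below take finitely many values. We write $\ent$ for entropy, $I$ for mutual information and $\KL$ for relative entropy. We use the chain rule, the data processing inequality and Pinsker's inequality freely, see~\cite{CT}, as well as the following two standard facts. If $Y_1,\dots,Y_N$ are independent given $(A,Z)$, then
\begin{equation}\label{subadd}
I(Y_1,\dots,Y_N;A\mid Z)\le\sum_{l=1}^N I(Y_l;A\mid Z).
\end{equation}
For distributions $P,P'$ and a real function $f$ on the same set,
\begin{equation}\label{dv}
\KL(P\,\|\,P')\ge \E_P f-\log\E_{P'}2^{f}.
\end{equation}

A \emph{source} is a pair $(Q,x)$ of random variables in which $x$ takes values in $V$. A \emph{sample of length $t$} is a sequence of $t$ vertices drawn independently from the law of $x$ given $Q$. A \emph{summary} of $Q$ is a random variable $W$ computed from $Q$ and fresh randomness. Given $Q$, it is independent of $x$ and of all samples. Note that $(W,x)$ is again a source.

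Fix $\tau\in(0,1)$ and an integer $r>2+2/\tau$. Put $\theta=1/(8r)$ and $\eta=D^{-\tau}$, let $T$ be the largest power of $r$ with $T\le D^{\tau}$, and let $A^*$ be a sample of length $T$. A summary $W$ is \emph{optimal} if the quantity $I(W;A^*)-\eta I(W;Q)$ is nonnegative and lies within $\eta/D$ of its supremum over all summaries. An optimal summary exists, because this quantity is bounded above and vanishes for constant $W$. By~\eqref{subadd} we have $I(W;A^*)\le I(Q;A^*)\le T\,I(Q;x)$, so an optimal summary satisfies
\begin{equation}\label{cheap}
I(W;Q)\le D^{2\tau}I(Q;x).
\end{equation}
Moreover, whenever $(W,U)$ is also a summary, the chain rule gives
\begin{equation}\label{sdpi}
I(U;A^*\mid W)\le\eta\, I(U;Q\mid W)+\eta/D.
\end{equation}
Conditioning until little more can be learned is the idea of correlation rounding~\cite{RT}. The next lemma says that once $W$ is known, the different pieces of a sample cannot all carry the same information. Its proof uses conditionally independent copies, a device of Zhang and Yeung~\cite{ZY}.

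\begin{lemma}\label{plateau}
Let $n$ be large in terms of $\tau$ and $r$, and let $W$ be an optimal summary. Let $A=(A_1,\dots,A_r)$ be a sample of length at most $T$, cut into $r$ pieces of equal length. Then every random variable $Y$ jointly distributed with $(W,A)$ satisfies
\[
\min_i I(Y;A_i\mid W)\le\max\{(1-\theta)\,I(Y;A\mid W),\ 1/D\}.
\]
\end{lemma}

\begin{proof}
All laws and informations in this proof are conditional on $W$, which we omit from the notation. Put $a=I(Y;A)$ and suppose that the conclusion fails. Then $a>1/D$, and $I(Y;A\mid A_i)\le\theta a$ for every $i$.

Write $A_{\le s}=(A_1,\dots,A_s)$. For each $s\le r$, draw $Y^s_1,Y^s_2,\dots$ from the law of $Y$ given $A_{\le s}$, using fresh randomness each time. Let
\[
\psi_s(N)=I(Y^s_{N+1};A_{\le s}\mid Y^s_1,\dots,Y^s_N).
\]
By the chain rule, $\sum_N\psi_s(N)\le\ent(A_{\le s})\le TD$. Let $N_s$ be the least $N\ge0$ with $\psi_s(N)\le4s\theta a$. Then $N_1\le TD/(4\theta a)\le2rTD^2$. Also $N_s\ge1$ for all $s$, since $\psi_s(0)\ge(1-\theta)a>a/2\ge4s\theta a$.

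Fix $s<r$, and put $U=(Y^s_1,\dots,Y^s_{N_s})$ and $U'=(Y^{s+1}_1,\dots,Y^{s+1}_{N_{s+1}})$. The definition of $N_{s+1}$ gives $I(U';A_{\le s+1})\ge(4s+4)\theta aN_{s+1}$, while~\eqref{subadd} gives $I(U';A_{\le s}\mid A_{s+1})\le\theta aN_{s+1}$. Hence
\[
I(U';A_{s+1})\ge(4s+3)\theta aN_{s+1}.
\]
Next, the triple $(Y^{s+1}_1,A_{\le s},U)$ has the same law as $(Y^s_{N_s+1},A_{\le s},U)$, and $U$ is independent of $(Y^{s+1}_1,A_{s+1})$ given $A_{\le s}$. Therefore
\[
I(Y^{s+1}_1;A_{\le s+1}\mid U)=\psi_s(N_s)+I(Y;A_{s+1}\mid A_{\le s})\le(4s+1)\theta a.
\]
By~\eqref{subadd}, $I(U';A_{s+1}\mid U)\le I(U';A_{\le s+1}\mid U)\le(4s+1)\theta aN_{s+1}$. It follows that
\[
I(U;A_{s+1})\ge I(U';A_{s+1})-I(U';A_{s+1}\mid U)\ge2\theta aN_{s+1}.
\]
On the other hand, $(W,U)$ is independent of $A_{s+1}$ given $Q$. We may thus regard $(W,U)$ as a summary and $A_{s+1}$ as a part of $A^*$. Since $I(U;Q)\le I(U;A_{\le s})\le aN_s$ by~\eqref{subadd}, inequality~\eqref{sdpi} yields
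\[
I(U;A_{s+1})\le\eta aN_s+\eta/D\le2\eta aN_s.
\]
So $N_{s+1}\le8r\eta N_s$ for all $s<r$, and
\[
1\le N_r\le(8r\eta)^{r-1}\cdot2rTD^2\le(8r)^rD^{2-\tau(r-2)}.
\]
As $\tau(r-2)>2$, this is false for large $n$.
\end{proof}

Two vertices are \emph{linked} if they are equal or adjacent. The \emph{pattern} of a family $(x_v)$ of vertices of $G$ is the graph on the index set in which $uv$ is an edge when $x_u$ and $x_v$ are linked. Let $H^*$ be obtained from $H$ by attaching a path with two edges to each vertex. No two vertices of $H^*$ have the same closed neighborhood, so a family with pattern $H^*$ has distinct members. Hence, if $G$ is $H$-free, then every pattern is $H^*$-free.

The next lemma concerns a sequence of $H$-free graphs with $n\to\infty$, each carrying a source. We fix a nonprincipal ultrafilter on the indices of the sequence. Limits are taken along it, and statements are required to hold on a set of indices that belongs to it. The parameters $\tau,r,k,\delta,\lambda$ and the graphs called $F$ do not depend on the index. In particular, a constant factor can be absorbed by any increase in an exponent of $D$. An event is \emph{frequent} if its probability has a positive limit. When a frequent event is split into a fixed number of events, one of them is frequent. The source is \emph{rich} if, for every $k$, the event that a sample of length $k$ has a complete pattern is frequent.

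\begin{lemma}\label{rich}
If $(Q,x)$ is rich and $W$ is an optimal summary of $Q$, then $(W,x)$ is rich.
\end{lemma}

\begin{proof}
A \emph{configuration} is a finite family $(A_v)$ of random sequences of vertices, called \emph{blocks}, that are jointly distributed with $W$ and satisfy the following conditions:
\begin{itemize}
\item The length of each block is a power of $r$ and is at most $T$.
\item Each pair $(W,A_v)$ has the law of $W$ together with a sample of the source $(Q,x)$.
\item The joint law does not change when the entries of any one block are permuted.
\end{itemize}
The \emph{cost} of the configuration is $\Gamma=\sum_v\ent(A_v\mid W)-\ent((A_v)_v\mid W)$. This is the relative entropy of the joint law with respect to the law in which the blocks are independent given $W$. It does not increase when blocks are deleted or shortened. For disjoint families $B$ and $Z$ of blocks we have
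\begin{equation}\label{split}
\Gamma(B,Z)=\Gamma(B)+\Gamma(Z)+I(B;Z\mid W).
\end{equation}
A graph $F$ is \emph{$(\delta,\lambda)$-realizable} if there is a configuration indexed by $V(F)$, with blocks of length at least $D^{\tau-\delta}$ and cost at most $D^{\lambda}$, in which it is frequent that the first entries of the blocks have pattern $F$. This property passes to induced subgraphs, and is preserved when $\delta$ or $\lambda$ increases.

Let $\Lambda$ be the set of reals $\lambda$ such that all complete graphs are $(\delta,\lambda)$-realizable for all $\delta>0$. A sample of length $kT$, cut into $k$ blocks, is a configuration of cost at most $kTD$. Since $(Q,x)$ is rich, it follows that $3\in\Lambda$. Suppose that $\Lambda$ contains a negative number. Then the complete graph on $k$ vertices is realized by a configuration whose cost tends to $0$. By Pinsker's inequality, the law of its first entries is within $o(1)$, in total variation, of the law of a sample of $(W,x)$ of length $k$. So $(W,x)$ is rich, as required.

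We may therefore assume that $\lambda^*=\inf\Lambda\ge0$, and look for a contradiction. Let $\cR$ be the class of graphs that are $(\delta,\lambda^*+\delta)$-realizable for all $\delta>0$. It is hereditary, contains all complete graphs, and does not contain $H^*$. It suffices to show that $\cR$ satisfies the remaining hypothesis of Lemma~\ref{closure}.

Define $\beta\in(0,1)$ by $r^{-\beta}=1-\theta$. Let $F\notin\cR$, and choose $\delta\in(0,\tau/2)$ such that $F$ is not $(2\delta,\lambda^*+2\delta)$-realizable. Since $\lambda^*-\beta\delta/2\notin\Lambda$, there are $k$ and $\delta_0\in(0,\beta\delta/4)$ such that the complete graph on $k$ vertices is not $(\delta_0,\lambda^*-\beta\delta/2)$-realizable. We show that this $k$ works.

Let $F_0\in\cR$ and $X_1,\dots,X_k$ be given. Take a configuration $(A_v)$ showing that $F_0$ is $(\delta_0,\lambda^*+\delta_0)$-realizable, and let $\Gamma$ be its cost. Consider a vertex $z$ outside $X_1\cup\dots\cup X_k$, and let $Y_z$ be the family of all blocks other than $A_z$. By~\eqref{split}, $I(Y_z;A_z\mid W)\le\Gamma$. By invariance under permutations, all pieces of $A_z$ of a given length carry the same amount of information on $Y_z$. We apply Lemma~\ref{plateau} successively $\lfloor\delta\log_rD\rfloor$ times, each time keeping the first piece. This gives an initial segment $A'_z$ of $A_z$, of length at least $D^{\tau-2\delta}$, such that
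\[
I(Y_z;A'_z\mid W)\le2D^{\lambda^*+\delta_0-\beta\delta}.
\]
Here we used that the right side exceeds $1/D$. Let $Z$ be the family of all the shortened blocks $A'_z$, and let $B_j=(A_v)_{v\in X_j}$. By the chain rule,
\begin{equation}\label{weak}
I(B_j;Z\mid W)\le\sum_zI(Y_z;A'_z\mid W)=O\big(D^{\lambda^*-3\beta\delta/4}\big).
\end{equation}

Now keep $W$ and $Z$, and redraw $B_1,\dots,B_k$ independently of each other, each from its law given $(W,Z)$. The law of each triple $(W,Z,B_j)$ is unchanged, and the result is again a configuration. By~\eqref{split}, its cost is
\[
\Gamma(Z)+\sum_{j=1}^k\big(\Gamma(B_j)+I(B_j;Z\mid W)\big)\le k\Gamma\le D^{\lambda^*+2\delta}.
\]
Let $p$ be the probability, given $(W,Z)$, that the first entries of the old configuration have pattern $F_0$. Given $(W,Z)$, the first entries of $Z$ and of the new $B_j$ agree with $F_0$ with probability at least $p$, independently for different $j$. So the new pattern is a rewiring of $F_0$ with probability at least $\E p^k\ge(\E p)^k$. Hence there is a rewiring $F_1$ that is frequently the new pattern.

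The graph $F_1$ is $(2\delta,\lambda^*+2\delta)$-realizable, so it is $F$-free. The blocks of a transversal have not been shortened, and they are now independent given $(W,Z)$. Their cost is therefore at most $\sum_jI(B_j;Z\mid W)$, which is at most $D^{\lambda^*-\beta\delta/2}$ by~\eqref{weak}. So each transversal induces a $(\delta_0,\lambda^*-\beta\delta/2)$-realizable subgraph of $F_1$. By the choice of $k$, it is not a clique.
\end{proof}

We can now prove the key lemma, which is again a statement about a single graph.

\begin{lemma}\label{key}
For every graph $H$ and every $\varepsilon\in(0,1)$ there is $c>0$ such that the following holds for all large $n$. Let $G$ be $H$-free, and let $(Q,x)$ be a source such that, for each value of $Q$, the possible values of $x$ form a clique. Then $Q$ has a summary $W$ with the following properties:
\begin{itemize}
\item $I(W;Q)\le D^{\varepsilon}\big(I(W;x)+1\big)$.
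\item Two vertices drawn independently from the law of $x$ given $W$ are linked with probability at least $c$.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $n\to\infty$ and $c\to0$. Its source is rich, since all its samples have complete patterns. Take $\tau=\varepsilon/4$. Let $Q_0=Q$, and let $Q_{j+1}$ be an optimal summary for the source $(Q_j,x)$. Each $Q_j$ is a summary of $Q$, and each source $(Q_j,x)$ is rich by Lemma~\ref{rich}.

The numbers $a_j=I(Q_j;x)+1$ lie between $1$ and $D+1$. Hence $a_j\le D^{\varepsilon/2}a_{j+1}$ for some $j\le\lceil4/\varepsilon\rceil$, and we may take the same $j$ on a set of indices in the ultrafilter. Put $W=Q_{j+1}$. By data processing and~\eqref{cheap},
\[
I(W;Q)\le I(Q_{j+1};Q_j)\le D^{\varepsilon/2}a_j\le D^{\varepsilon}a_{j+1}.
\]
This is the first property. The second holds because $(W,x)$ is rich and $c\to0$. So these graphs were not counterexamples.
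\end{proof}

\bigskip

We turn to the protocol. A distribution is on $V$ unless stated otherwise. A distribution $\nu$ is \emph{$\xi$-sparse in $G$} if two independent vertices with law $\nu$ are adjacent with probability at most $\xi$. A \emph{forecast} on a finite set $\cP$ of distributions is a probability distribution $\rho$ on $\cP$. Its \emph{gain} over a distribution $\mu$, at a vertex $x$ with $\mu(x)>0$, is
\[
g_\mu(\rho,x)=\E_{p\sim\rho}\log^+\frac{p(x)}{\mu(x)},\qquad\text{where }\log^+u=\log\max\{u,1\}.
\]
The gain is nonnegative and linear in $\rho$. In the protocol, both players will know $\cP$, but only one of them will know $\rho$. Given $\varepsilon\in(0,1/4]$ and $w_0\ge1$, we measure gains on the scales
\[
w_j=w_0m^j\quad(j\ge0),\qquad\text{where }m=\lceil D^{\varepsilon}\rceil.
\]

\begin{lemma}\label{codebook}
For all $H$, $\varepsilon$ and $w_0$, the following holds if $\xi>0$ is small enough and $n$ is large. Let $G$ be $H$-free and let $\nu$ be $\xi$-sparse in $G$. Then there are sets of distributions $\cP_0,\cP_1,\dots$ with $\log|\cP_j|\le9m^2w_j$ such that, for every clique $K$, there are forecasts $\rho_j$ on $\cP_j$ satisfying
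\[
\sum_{j\ge0}\frac{g_\nu(\rho_j,x)}{w_j}\ge\frac12\qquad\text{for every }x\in K\text{ with }n^{-2}\le\nu(x)\le\xi.
\]
\end{lemma}

\begin{proof}
Let $c$ be given by Lemma~\ref{key}, and assume that $c\log\frac1{2\xi}\ge8w_0+1$. Let $M$ be the set of vertices $x$ with $n^{-2}\le\nu(x)\le\xi$, and let $d=\lceil D^5\rceil$. A \emph{list} is a sequence $Q=(x_1,\dots,x_d)$ of pairwise linked vertices of $M$. For a distribution $p$, put
\[
g(p,Q)=\frac1d\sum_{l=1}^d\log^+\frac{p(x_l)}{\nu(x_l)}\ \in[0,2D].
\]
We claim that for every random list $Q$ there are $p$ and $j$ such that
\begin{equation}\label{cover}
\Pr[g(p,Q)\ge w_j]\ge2^{-8m^2w_j}.
\end{equation}

Let $x$ be a uniformly chosen entry of $Q$, let $W$ be given by Lemma~\ref{key}, and let $p_W$ be the law of $x$ given $W$. Put $\gamma=\E\,\KL(p_W\,\|\,\nu)$. Then $\E\,g(p_W,Q)\ge\gamma\ge I(W;x)$. The set of linked pairs in $M\times M$ has measure at most $2\xi$ under $\nu\otimes\nu$, and expected measure at least $c$ under $p_W\otimes p_W$. Apply~\eqref{dv} to these two measures, with $f$ equal to $\log\frac1{2\xi}$ on this set and to $0$ elsewhere. Averaging over $W$ gives $2\gamma\ge c\log\frac1{2\xi}-1$. Hence $\gamma\ge4w_0$ and $I(W;Q)\le m(\gamma+1)\le2m\gamma$.

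Next apply~\eqref{dv} to the joint law of $(W,Q)$ and the product of its marginals, with $f=4m\,g(p_W,Q)$. Under the product law we get $\log\E\,2^f\ge4m\gamma-I(W;Q)\ge8mw_0$. So some fixed $p$ satisfies $\E_Q\,2^{4m\,g(p,Q)}\ge2^{8mw_0}$. If~\eqref{cover} failed for this $p$ and all $j$, this expectation would be at most
\[
2^{4mw_0}+\sum_{j\ge0}2^{4mw_{j+1}-8m^2w_j}\le2^{4mw_0}+1<2^{8mw_0}.
\]
This proves the claim.

Start with $\cP_j=\{\nu\}$ for all $j$, and with all lists uncovered. As long as some lists are uncovered, apply the claim to a uniformly random uncovered list, add $p$ to $\cP_j$, and declare the lists with $g(p,Q)\ge w_j$ covered. There are at most $n^d$ lists, so at the end $|\cP_j|\le2^{8m^2w_j}d\ln n+2\le2^{9m^2w_j}$. Only scales $w_j\le2D$ are used.

For each $j$ with $w_j\le2D$ and each $p\in\cP_j$, define a function $\varphi_{j,p}\colon M\to[0,2D]$ by $\varphi_{j,p}(x)=w_j^{-1}\log^+(p(x)/\nu(x))$. Since $m^2=O(D^{1/2})$, there are at most $2^{D^2}$ such functions. On every list, one of them has average at least $1$. We pass from lists to arbitrary weights by sampling, as in~\cite{LY}. Let $K$ be a clique meeting $M$, and let $\sigma$ be a distribution on $K\cap M$. Draw $d$ vertices independently from $\sigma$. By Hoeffding's inequality, the average of a given function on this list exceeds its mean under $\sigma$ by $1/2$ or more with probability at most $e^{-D^3/8}$. By the union bound there is a list on which this happens for no function. Hence some $\varphi_{j,p}$ has mean at least $1/2$ under $\sigma$.

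As $\sigma$ was arbitrary, the minimax theorem gives a random pair $(j,p)$ with $\E\,\varphi_{j,p}(x)\ge1/2$ for all $x\in K\cap M$. Let $\rho_j$ be the law of $p$ given $j$, or any forecast if $j$ has probability zero.
\end{proof}

To apply Lemma~\ref{codebook} to an arbitrary distribution, we use a weighted form of Theorem~\ref{rodl}.

\begin{lemma}\label{partition}
For every $H$ and every $\xi>0$ there is $N$ such that, if $G$ is $H$-free and $\mu$ is a distribution, then $V$ can be partitioned into a set $U_0$ with $\mu(U_0)\le\xi$ and at most $N$ further sets $U_l$ of positive measure, where $\mu$ conditioned on each $U_l$ with $l\ge1$ is $\xi$-sparse in $G$ or in $\overline G$.
\end{lemma}

\begin{proof}
It is enough to find one such set $U$ with $\mu(U)$ bounded below in terms of $H$ and $\xi$, and then to repeat on the rest. Let $\delta$ be given by Theorem~\ref{rodl} for $H^*$ and $\xi/8$. If some vertex has measure at least $\delta/16$, it forms a suitable set by itself. Assume that there is no such vertex.

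If $\mu$ is rational, apply Theorem~\ref{rodl} to the pattern of a family in which each vertex $x$ occurs with frequency $\mu(x)$. After complementing $G$ if necessary, we get a function $0\le\nu\le\mu$ of total mass $s\ge\delta$ such that the sum of $\nu(x)\nu(y)$ over ordered adjacent pairs is at most $\xi s^2/8$. By compactness, such a function exists for every $\mu$.

Put each vertex $x$ with $\mu(x)>0$ in $U$ independently with probability $\nu(x)/\mu(x)$. Then $\mu(U)$ has mean $s$ and variance at most $\delta s/16\le s^2/16$, so $\mu(U)\ge s/2$ with probability at least $3/4$. With probability at least $1/2$, the sum of $\mu(x)\mu(y)$ over ordered adjacent pairs of $U$ is at most $\xi s^2/4$. A set $U$ with both properties is suitable.
\end{proof}

A forecast is too long to be sent. The next lemma shows that a short message either makes its gain public or moves it up to the next scale. The proof is a multiplicative weights argument in the style of Littlestone and Warmuth~\cite{LW}.

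\begin{lemma}\label{learn}
Suppose that both players know a distribution $\mu$ with full support, reals $L\ge1$ and $w>0$, and a set $\cP$ of at most $2^L$ distributions. A player who holds a forecast $\rho$ on $\cP$ can send at most $2mL(4L/w+1)$ bits that determine a distribution $q$ and a set $\cP'$ of at most $2^{mL}$ distributions, and can choose a forecast $\rho'$ on $\cP'$, so that every vertex $x$ with $g_\mu(\rho,x)\ge w+1$ satisfies one of the following:
\begin{itemize}
\item $q(x)\ge2^{w/2}\mu(x)$.
\item $g_\mu(\rho',x)\ge mw/4$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p\in\cP$ let $f_p=(1+p/\mu)/2$. This function is positive, has mean $1$ under $\mu$, and satisfies $\log f_p\ge\log^+(p/\mu)-1$. The players maintain a common distribution $\pi$ on $\cP$, initially uniform. Given $\pi$, put
\[
q=\mu\cdot\E_{p\sim\pi}f_p\qquad\text{and}\qquad X=\{x:q(x)<2^{w/2}\mu(x)\}.
\]
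Then $q$ is a distribution, so $X$ is nonempty. For a possibly empty sequence $s=(p_1,\dots,p_k)$ in $\cP$, let $\nu_s$ be the distribution supported on $X$ and proportional there to $\mu f_{p_1}\cdots f_{p_k}$. Put $z_s(p)=\E_{\nu_s}f_p$. By the definition of $X$, we have $\E_{p\sim\pi}z_s(p)\le2^{w/2}$.

Suppose that some sequence $s$ of length less than $m$ has $\E_{p\sim\rho}\log z_s(p)\ge3w/4$. Then the player sends $s$, and $\pi$ is replaced by the distribution proportional to $\pi z_s$. This decreases $\KL(\rho\,\|\,\pi)$ by $\E_\rho\log z_s-\log\E_\pi z_s\ge w/4$. Initially $\KL(\rho\,\|\,\pi)\le L$, so there are at most $4L/w$ updates. When no such sequence exists, the player sends a stop symbol. Each message has at most $2^{mL}$ possible values, which gives the bound on the number of bits.

With the final $\pi$, let $\cP'$ consist of the $\nu_s$ with $s$ of length $m$. Let $\rho'$ be the law of $\nu_s$ when the entries of $s$ are drawn independently from $\rho$. A vertex outside $X$ satisfies the first alternative. For $x\in X$ we have $\nu_\emptyset(x)\ge\mu(x)$, and hence
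\[
\log\frac{\nu_s(x)}{\mu(x)}\ge\sum_{l=1}^m\Big(\log f_{p_l}(x)-\log z_{(p_1,\dots,p_{l-1})}(p_l)\Big).
\]
If $g_\mu(\rho,x)\ge w+1$, then each term has expectation at least $w-3w/4$, which gives the second alternative.
\end{proof}

\begin{theorem}\label{main}
For every graph $H$, all $H$-free graphs $G$ satisfy $\cc(G)\le(\log n)^{1+o(1)}$. Consequently, by Theorem~\ref{yan}, they have CS-separators of size $2^{(\log n)^{1+o(1)}}$. Taking for $H$ the cycle of length five, the stable set polytope of every perfect graph is a projection of a polytope with at most $2^{(\log n)^{1+o(1)}}$ facets.
\end{theorem}

\begin{proof}
Fix an integer $R\ge4$. We show that $\cc(G)=O(D^{1+6/R})$, where here and below $n$ is large and the implied constants depend only on $H$ and $R$. Take $\varepsilon=1/R$ and $w_0=200^{R+3}$, and put $c_i=200^{-i-1}$. We prove the following statement by induction on $i$, for $0\le i\le R+1$.

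\begin{quote}
For every distribution $\mu$ with full support that both players know, there is a protocol of $O(m^5w_i)$ bits with two possible outcomes. Either it finds a vertex of $K\cap S$. Or it ends with sets $\cP_j$ $(j\ge i)$ known to both players, where $\log|\cP_j|=O(m^2w_j)$, and with forecasts $\rho^A_j$ of Alice and $\rho^B_j$ of Bob on $\cP_j$, such that if $K\cap S=\{v\}$ then
\begin{equation}\label{score}
\sum_{j\ge i}\frac{g_\mu(\rho^A_j,v)+g_\mu(\rho^B_j,v)}{w_j}\ge c_i.
\end{equation}
\end{quote}

This statement implies the theorem. Indeed, take $i=R+1$ and $\mu$ uniform. All gains are then at most $D$, so the left side of~\eqref{score} is at most $4D/w_{R+1}\le4D^{-1/R}<c_{R+1}$. The second outcome therefore shows that $K$ and $S$ are disjoint. The number of bits is $O(m^{R+6})=O(D^{1+6/R})$.

For $i=0$, choose $\xi\le2^{-w_0-1}$ small enough for Lemma~\ref{codebook} to apply to both $H$ and $\overline H$. Take the partition of Lemma~\ref{partition}, and let $\nu_l$ be $\mu$ conditioned on $U_l$, for $l\ge1$. The players test every vertex $x$ with $\nu_l(x)>\xi$ for some $l$, which takes $O(1)$ bits. Suppose that none of these is in $K\cap S$.

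If $\nu_l$ is $\xi$-sparse in $G$, Alice applies Lemma~\ref{codebook} to $\nu_l$ and $K$. Otherwise Bob applies it to $\nu_l$ and $S$ in $\overline G$. This gives sets $\cP_{l,j}$ that do not depend on $K$ or $S$, and forecasts $\rho_{l,j}$ held by one player. Let $U^*$ consist of $U_0$ and the vertices with $\mu(x)<n^{-2}$, so that $\mu(U^*)\le2^{-w_0}$. Let $p^*$ be $\mu$ conditioned on $U^*$, or $\mu$ itself if $U^*$ is empty. Let $\cP_j$ consist of $p^*$ and all distributions
\[
p=\mu\mathbf 1_{U_0}+\sum_{l\ge1}\mu(U_l)\,p_l,\qquad p_l\in\cP_{l,j}.
\]
Each player's forecast on $\cP_j$ chooses $p^*$ with probability $1/2$. Otherwise it draws $p_l$ from $\rho_{l,j}$ for the indices $l$ handled by this player, and chooses the other $p_l$ arbitrarily. If $v\in U^*$, then $p^*(v)\ge2^{w_0}\mu(v)$ and~\eqref{score} holds. If not, then $v\in U_l$ for some $l\ge1$ with $n^{-2}\le\nu_l(v)\le\xi$. Since $p(v)/\mu(v)\ge p_l(v)/\nu_l(v)$, the left side of~\eqref{score} is at least $1/4$.

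Now assume the statement for some $i\le R$. Write $c=c_i$, and note that $cw_i\ge1600$. Starting from $\mu_0=\mu$, the players play $m$ rounds, numbered $t=0,\dots,m-1$, and stop at once if they find a common vertex. In round $t$ they run the protocol of level $i$ for $\mu_t$. Then each of them applies Lemma~\ref{learn} to $\mu_t$ and to his or her forecast on $\cP_i$, with $w=cw_i/8$ and $L=O(m^2w_i)$. This produces two distributions $q^A$ and $q^B$ known to both, and one new forecast $\rho'$ for each player. They put
\[
\mu_{t+1}=(\mu_t+q^A+q^B)/3.
\]
A round takes $O(m^5w_i)$ bits, so all rounds together take $O(m^5w_{i+1})$ bits.

For $j\ge i+1$, the final forecast of a player at scale $j$ is the average of three forecasts. The first is the point mass at $\mu_m$. The second is the average over all rounds of this player's forecasts $\rho'$. The third is the average over all rounds of the forecasts at scale $j$ that the protocol of level $i$ gave to this player. The final set $\cP_j$ is the union of the $O(m)$ sets that carry these forecasts. It is known to both players, and $\log|\cP_j|=O(m^2w_j)$ because $mL=O(m^2w_{i+1})$.

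Suppose that $K\cap S=\{v\}$, and consider inequality~\eqref{score} in round $t$. If its term $j=i$ is at least $c/2$, then one player has gain at least $cw_i/4\ge w+1$ at $v$, and Lemma~\ref{learn} applies. So each round can be assigned one of three types:
\begin{enumerate}
\item One of $q^A(v)$ and $q^B(v)$ is at least $2^{cw_i/16}\mu_t(v)$.
\item One of the two forecasts $\rho'$ has $g_{\mu_t}(\rho',v)\ge cw_{i+1}/32$.
\item The terms $j>i$ of~\eqref{score}, with $\mu_t$ in place of $\mu$, sum to at least $c/2$.
\end{enumerate}
Let $\alpha_1,\alpha_2,\alpha_3$ be the proportions of rounds of these types. Since $\mu_{t+1}\ge\max\{\mu_t,q^A,q^B\}/4$, we have
\[
\log\frac{\mu_m(v)}{\mu(v)}\ge\frac{\alpha_1cw_{i+1}}{16}-2m.
\]
For the same reason $\mu_t\ge4^{-m}\mu$, so a gain drops by at most $2m$ when it is measured over $\mu$ instead of $\mu_t$. Finally $2m/w_{i+1}=2/w_i$ and $\sum_{j>i}2m/w_j\le4/w_i$. Adding the contributions of the three parts of the final forecasts, we see that the left side of~\eqref{score} at level $i+1$ is at least
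\[
\frac13\left[\Big(\frac{\alpha_1c}{16}-\frac2{w_i}\Big)+\Big(\frac{\alpha_2c}{32}-\frac2{w_i}\Big)+\Big(\frac{\alpha_3c}{2}-\frac8{w_i}\Big)\right]\ge\frac c{96}-\frac4{w_i}\ge\frac c{200}=c_{i+1}.
\]
This completes the induction.
\end{proof}

\end{document}
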